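\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\D{\mathbb{D}}\def\Z{\mathbb{Z}}
\def\bE{\mathbf{E}}\def\cZ{\mathcal{Z}}\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}\def\cE{\mathcal{E}}
\def\Re{\operatorname{Re}}\def\tr{\operatorname{tr}}
\def\bra{\langle}\def\ket{\rangle}\def\dbar{\overline{\partial}}

\begin{document}
\title{Zeros of Gaussian analytic functions as Gibbs states:\\
uniqueness, zero-one laws and a phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact Dobrushin--Lanford--Ruelle equations for the zeros of the Gaussian entire function, and we prove that in a natural growth class they have no other solution of the same density. Stationarity is not assumed. It follows that these zeros have a trivial tail $\sigma$-field. We prove the same zero-one law for the Gaussian Laurent series on an annulus and for the hyperbolic Gaussian analytic function (GAF) of intensity $L\ge1$. The law fails for $L<1/2$, so the hyperbolic family has a phase transition.

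We also obtain the conditional law of the zeros in a bounded set, given all the other zeros, for a general class of GAFs on the plane and on finitely connected domains. The outside zeros determine the divisor class of the inside zeros, and within this class the law is Gibbsian. On an annulus it is a Coulomb gas conditioned on the product of the moduli modulo powers of the inner radius.
\end{abstract}

\section{Introduction and Main Results}
\subsection{GAFs and conditioning on zeros}

Let $H$ be a Hilbert space of analytic functions on a domain $D\subset\C$, with reproducing kernel $K$ and orthonormal basis $(e_n)$. If $\zeta_n$ are independent standard complex Gaussian variables, then $X=\sum\zeta_ne_n$ is the \textit{Gaussian analytic function} (GAF) of $H$ \cite{HKPV}. We write $\mu$ for its law, $\cZ$ for its zero set and $m$ for Lebesgue measure. Three examples guide this paper:
\[
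X_\C=\sum_{n\ge0}\frac{\zeta_nz^n}{\sqrt{n!}},\quad
X_\D^{(L)}=\sum_{n\ge0}\sqrt{\frac{\Gamma(n+L)}{n!\,\Gamma(L)}}\,\zeta_nz^n,\quad
X_{\A_q}^r=\sum_{n\in\Z}\frac{\zeta_nz^n}{\sqrt{1+rq^{2n}}}.
\]
They live on $\C$, on the unit disk $\D$ and on $\A_q=\{q<|z|<1\}$, and $L,r>0$. Peres and Vir\'ag \cite{PV} proved that the zeros of $X_\D^{(1)}$ form a determinantal point process (DPP). Katori and Shirai \cite{KS} computed all correlation functions of the zeros of $X_{\A_q}^r$ and studied them as an interacting particle system. They showed that conditioning on a zero at $a$ changes $r$ into $r|a|^2$, and asked for a geometric explanation \cite[Section 4, problem (2)]{KS}.

The interaction in an infinite particle system is specified by the law of the particles in a bounded set $B$ given those outside, that is, by the Dobrushin--Lanford--Ruelle (DLR) equations. There are three basic questions. What are these laws? Do they determine the process? Is the process a pure phase, in the sense that its tail $\sigma$-field is trivial?

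DPPs with Hermitian kernels have trivial tails \cite{OO,Lyo,BQS}. For the zeros of $X_\D^{(1)}$, insertion and deletion tolerance was proved by Holroyd and Soo \cite{HS}, and the conditional laws were computed by Bufetov \cite{Buf}. For the one-dimensional log-gas, the DLR equations were established in \cite{DHLM}, uniqueness among stationary solutions of finite energy in \cite{As}, and tail triviality in \cite{AS}.

Less is known for zeros that are not determinantal. Ghosh and Peres \cite{GP} proved that the zeros of $X_\C$ outside $B$ determine the number and the sum of those inside, and that the conditional law has a positive density under these constraints. This density is known up to two-sided bounds by a squared Vandermonde determinant \cite{Gho}. The results were extended to the series $\sum\zeta_nz^n/(n!)^{\alpha/2}$ in \cite{GK,GGT}, where the second paper develops an approximate Gibbs property as a substitute for an exact one.

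We answer all three questions for $X_\C$. Our principal results are the uniqueness theorem (Theorem \ref{thm:plane}) and the zero-one laws (Theorem \ref{thm:tail}). We begin with the conditional laws, which can be described in general.

\subsection{Divisor classes and conditional laws}

Throughout, $\dim H=\infty$. Either $D=\C$ and $\Gamma=\{\infty\}$, or $D$ is bounded and its boundary $\Gamma$ consists of finitely many disjoint circles. Let $\cM$ be the algebra of functions meromorphic in a neighborhood of $D\cup\Gamma$ with no pole on $\Gamma$. We assume the following.
\begin{description}
\item[(A1)] If $u\in H$, $\varphi\in\cM$ and $\varphi u$ is analytic in $D$, then $\varphi u\in H$.
\item[(A2)] If $D$ is bounded, then $|u(z)|^2/K(z,z)\to0$ as $z\to\Gamma$ for every $u\in H$.
\end{description}
No symmetry is required. The three examples satisfy these assumptions. So does the space of analytic functions in $L^2(w\,dm)$ for any positive continuous weight $w$; for (A2), multiply $u$ by high powers of a peak function.

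Let $\cU=\{\varphi\in\cM:|\varphi|=1\text{ on }\Gamma\}$. Let $\cU_H$ be the subgroup of those $\varphi\in\cU$ for which the Hermitian form
\begin{equation}\label{eq:form}
\|\varphi u\|^2-\|u\|^2\qquad\text{on }\{u\in H:\varphi u\in H\}
\end{equation}
is Hilbert--Schmidt. Two finite sets $\xi,\eta\subset D$ are in the same \textit{class} if some $\varphi\in\cU_H$ has divisor $\eta-\xi$ in $D$. This $\varphi$ is unique up to a unimodular constant, because
\[
|\varphi|=\beta_\eta/\beta_\xi,\qquad \beta_\xi:=\prod_{a\in\xi}\beta_a .
\]
Here $\beta_a(z)=|z-a|$ if $D=\C$, and otherwise $\beta_a(z)=e^{-G(z,a)}$ with $G$ the Green function of $D$.

Let $X^\xi$ be the GAF of $H_\xi=\{u\in H:u|_\xi=0\}$. For $\varphi$ as above, let $\lambda_j$ be the eigenvalues of \eqref{eq:form} on $H_\xi$, and let $\zeta_j'$ be the coordinates of $X^\xi$ in an eigenbasis. We put
\begin{equation}\label{eq:ell}
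\ell_\varphi(X^\xi)=\prod_j(1+\lambda_j)\,e^{-\lambda_j|\zeta_j'|^2}.
\end{equation}
The product converges a.s.\ to a positive limit. It is a regularization of the Boltzmann factor $\exp(\|X\|^2-\|\varphi X\|^2)$, in which both norms are infinite. We write $K(\eta)$ for the matrix $(K(a,b))_{a,b\in\eta}$.

\begin{thm}\label{thm:gibbs}
Assume {\rm(A1)} and {\rm(A2)}. Let $B$ be open and relatively compact in $D$, and put $\xi=\cZ\cap B$.
\begin{description}
\item[\rm(i)] The classes are the fibers of a Borel map $\eta\mapsto[\eta]$ into a standard Borel space. Both $[\xi]$ and $Y=|X|/\beta_\xi$ are a.s.\ determined by $\cZ\setminus B$.
\item[\rm(ii)] Let $\Lambda$ be the law of the Poisson process of intensity $m/\pi$ on $B$, and let $\Lambda^c$ be its conditional law given the class $c$. Almost surely, the conditional law of $\xi$ given $\cZ\setminus B$ is proportional to
\begin{equation}\label{eq:gibbs}
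\frac{\prod_{a\in\eta}|(\varphi X)'(a)|^2}{\det K(\eta)}\;\ell_\varphi(X)\;\Lambda^{[\xi]}(d\eta),
\end{equation}
where $\varphi\in\cU_H$ has divisor $\eta-\xi$.
\end{description}
\end{thm}

In \eqref{eq:gibbs} we use any jointly measurable version of \eqref{eq:ell}. Put $\beta_\eta'(a)=\lim_{z\to a}\beta_\eta(z)/|z-a|$ for $a\in\eta$.

\begin{cor}\label{cor:examples}
{\rm(i)} For $X_\D^{(L)}$ with any $L>0$, there is only one class. Hence the conditional law is equivalent to the Poisson law $\Lambda$.

{\rm(ii)} For $X_{\A_q}^r$, the class of $\eta$ is $\prod_{a\in\eta}|a|$ modulo $q^{\Z}$. The conditional law is proportional to
\begin{equation}\label{eq:coulomb}
\prod_{\{a,b\}\subset\eta}e^{-2G(a,b)}\prod_{a\in\eta}\beta_a'(a)\,Y(a)^2\,|a|^{\log(r/q)/\log q}\;\Lambda^{[\xi]}(d\eta),
\end{equation}
where the first product is over pairs of distinct points. The outside zeros determine whether $\xi$ is empty. If it is not, every sufficiently large value of $\#\xi$ has positive conditional probability.
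\end{cor}

\begin{rem}
This answers the question of \cite{KS} quoted above. The zeros of $X^r_{\A_q}$ depend in law only on $\sqrt r$ modulo $q^\Z$. This is a point of the group of divisor classes, which is a circle, and a zero at $a$ translates it by the class of $a$. On the disk the group is trivial.
\end{rem}

\begin{rem}
Reconstruction of $|X|$ from all of its zeros is known for $X^{(L)}_\D$ \cite{PV} and for $X_\C$ (see \cite{GP}). For DPPs, Bufetov and Qiu \cite{BQ} compare Palm measures by using that $H_\xi$ and $H_\eta$ differ by a multiplier. We use the same observation for Gaussian measures.
\end{rem}

\subsection{Uniqueness of the Gibbs state in the plane}

Let $d\gamma=e^{-|z|^2}dm/\pi$ and $\D_R=\{|z|<R\}$. The space $H$ of $X_\C$ consists of the entire functions in $L^2(\gamma)$. We call an entire function $F$ \textit{admissible} if
\begin{description}
\item[(a)] $\int(1+|z|)^{-3}|F|^2d\gamma<\infty$;
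\item[(b)] $I(R):=\int_{1<|z|<R}z^{-2}|F|^2d\gamma$ converges as $R\to\infty$;
\item[(c)] $F$ has $(1+o(1))R^2$ zeros in $\D_R$, counted with multiplicity.
\end{description}
Condition (c) fixes the density. By (a) and (b), the energy difference
\[
\cE(\varphi F,F)=\lim_{R\to\infty}\int_{\D_R}\big(|\varphi F|^2-|F|^2\big)\,d\gamma
\]
exists whenever $\varphi=1+O(z^{-2})$ is rational and $\varphi F$ is entire.

Put $p_\eta(z)=\prod_{a\in\eta}(z-a)$. Given a bounded open set $B$, write $F=p_\xi g$, where $\xi$ lists the zeros of $F$ in $B$. Let $n$ and $s$ be their number and their sum. A random admissible $F$ satisfies the \textit{DLR equation in $B$} if, given $(|g|,n,s)$, the law of $\xi$ has density proportional to
\begin{equation}\label{eq:DLR}
\prod_{j<k}|a_j-a_k|^2\;\prod_{j=1}^n|g(a_j)|^2\;e^{-\cE(p_\eta g,\,F)}
\end{equation}
with respect to Lebesgue measure on $\{\eta=(a_1,\dots,a_n)\in B^n:\sum a_j=s\}$. After normalization, \eqref{eq:DLR} depends only on $(|g|,n,s)$.

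\begin{thm}\label{thm:plane}
{\rm(i)} $X_\C$ is a.s.\ admissible and satisfies the DLR equation in every bounded open set $B$. The data $(|g|,n,s)$ and $\cZ\setminus B$ a.s.\ determine each other.

{\rm(ii)} Let $F$ be a random admissible function that satisfies the DLR equation in $\D_R$ for every $R$. Then $|F|$ has the law of $|X_\C|$. In particular, the zeros of $F$ are distributed as those of $X_\C$.
\end{thm}

\begin{rem}
Part (ii) assumes neither translation invariance nor any moment bound. The truncations of $X_\C$ satisfy (a), (b) and the DLR equations, by the classical formula for the joint density of their roots \cite{BBL,FH}. So (c) cannot be omitted. That formula is the finite-dimensional ancestor of \eqref{eq:DLR}.
\end{rem}

The idea of (ii) is that adding a polynomial to $F$ barely moves its distant zeros. The shift can therefore be imitated by moving only the zeros in $\D_R$. The DLR equation gives the cost of this move, and in the limit it yields the Cameron--Martin formula.

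\subsection{Zero-one laws and a phase transition}

The tail $\sigma$-field of $\cZ$ is $\bigcap_B\sigma(\cZ\setminus B)$, with $B$ relatively compact in $D$.

\begin{thm}\label{thm:tail}
The tail $\sigma$-field of the zeros is trivial for
\begin{description}
\item[\rm(i)] $X_\C$;
\item[\rm(ii)] $X_\D^{(L)}$ with $L\ge1$;
\item[\rm(iii)] $X_{\A_q}^r$ with any $q\in(0,1)$ and $r>0$.
\end{description}
It is not trivial for $X_\D^{(L)}$ with $0<L<1/2$.
\end{thm}

The case $L=1$ is known, since the zeros form a DPP. The last assertion is an immediate consequence of a theorem of Buckley and Nishry \cite{BN}. Conditioning on a tail event preserves the conditional laws. Thus the hyperbolic zero process is a pure phase for $L\ge1$, and a mixture of different Gibbs states for $L<1/2$. We do not settle the range $1/2\le L<1$.

\medskip
Section \ref{sec:prelim} collects the tools, Section \ref{sec:proofs} contains the proofs, and Section \ref{sec:remarks} lists open problems.

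\section{Preliminaries}\label{sec:prelim}
\subsection{Gaussian formulas}

Let $\xi$ be finite. Take a nonzero $u\in H_\xi$ and divide out its zero at one point $a\in\xi$. By (A1) we get an element of $H$ that vanishes on $\xi\setminus\{a\}$ and not at $a$. Hence $\det K(\xi)>0$. The zeros of $X$ are then a.s.\ simple \cite[Lemma 2.4.1]{HKPV}. The weighted Kac--Rice formula \cite[Chapter 6]{AW} states that
\begin{equation}\label{eq:KR}
\bE\sum_{\xi\subset\cZ,\ \#\xi=n}\Phi(\xi,X)
=\frac1{n!\,\pi^n}\int_{D^n}\frac{\bE\big[\Phi(\xi,X^\xi)\prod_{a\in\xi}|(X^\xi)'(a)|^2\big]}{\det K(\xi)}\,m^{\otimes n}(d\xi).
\end{equation}
It is an identity of measures, so it holds for all nonnegative or integrable Borel functions $\Phi$.

For a Hermitian Hilbert--Schmidt operator $A$ with eigenvalues $\lambda_j$, put $Q_A=\sum\lambda_j(|\zeta_j'|^2-1)$. This variable is linear in $A$, has variance $\|A\|_2^2$, and equals $\bra AX,X\ket-\tr A$ if $A$ is of trace class. The regularized determinant $\det_2(1+A)=\prod(1+\lambda_j)e^{-\lambda_j}$ is continuous in the Hilbert--Schmidt norm $\|\cdot\|_2$.

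Let $\varphi\in\cU_H$ have divisor $\eta-\xi$, and let $A$ represent \eqref{eq:form} on $H_\xi$. By (A1), $X^\eta/\varphi$ is the GAF of $H_\xi$ with the norm $\|\varphi u\|$. Its coordinates are independent with variances $1/(1+\lambda_j)$. Kakutani's theorem therefore gives
\begin{equation}\label{eq:RN}
\frac{d\,\mathrm{Law}(X^\eta/\varphi)}{d\,\mathrm{Law}(X^\xi)}=\ell_\varphi={\det}_2(1+A)\,e^{-Q_A}.
\end{equation}
If the norm of $H$ is that of $L^2(\nu)$, then the form $\int\psi|u|^2d\nu$, on any closed subspace of $H$, has
\begin{equation}\label{eq:Toeplitz}
\|A\|_2^2\le\int|\psi(z)|^2K(z,z)\,d\nu(z).
\end{equation}

Let $\zeta,\zeta'$ be jointly standard complex Gaussian with $\varrho=\bE[\zeta\overline{\zeta'}]$. Then
\begin{gather}
0\le\mathrm{Cov}(\log|\zeta|,\log|\zeta'|)\le|\varrho|^2/2,\label{eq:logcov}\\
\Big|\bE\Big[\big(1/\zeta-\overline\zeta\big)\overline{\big(1/\zeta'-\overline{\zeta'}\big)}\Big]\Big|
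=\sum_{k\ge1}\frac{|\varrho|^{2k+1}}{k+1}\le\log\frac1{1-|\varrho|^2}\qquad(|\varrho|<1).\label{eq:invcov}
\end{gather}
The first is \cite[Lemma 3.5.2]{HKPV}. For the second, the formula $\bE[1/(\zeta+x)]=(1-e^{-|x|^2})/x$ shows that $1/\zeta$ has the Hermite expansion $\sum_{k\ge0}(-1)^k{:}\zeta^k\overline\zeta^{k+1}{:}/(k+1)!$, and the $k$th Wick product has squared norm $k!(k+1)!$.

A \textit{cylinder function} is $\Psi(u)=\Psi_0(u(z_1),\dots,u(z_k))$ with $\Psi_0\in C_c^\infty(\C^k)$. For $h=\sum h_ne_n\in H$ put
\[
\partial_h\Psi=\sum_jh(z_j)\,\partial_j\Psi_0,\qquad \bra h,X\ket=\sum_nh_n\overline{\zeta_n},
\]
where $\partial_j$ is the holomorphic derivative. Integration by parts gives $\bE[\partial_h\Psi]=\bE[\Psi\bra h,X\ket]$. We need the converse, which is Stein's characterization.

\begin{lem}\label{lem:stein}
Let $J$ be a bounded real function of $X$. Suppose that $\bE[J\,\partial_h\Psi]=\bE[J\Psi\bra h,X\ket]$ for all cylinder functions $\Psi$ and all $h$ in a total subset of $H$. Then $J$ is a.s.\ constant.
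\end{lem}
\begin{proof}
The identity extends to all $h\in H$. It also extends to $\Psi=e^{2it\Re\bra h,X\ket}$ when $h$ is a finite combination of kernels. Together with its complex conjugate, it shows that $f(t)=\bE[J\Psi]$ solves $f'=-2t\|h\|^2f$. So $J\mu$ and $\bE[J]\mu$ have the same finite-dimensional marginals.
\end{proof}

\subsection{Multiplication operators}\label{sec:mult}

For $\varphi\in\cM$, the space $\{u\in H:\varphi u\in H\}$ is closed and of finite codimension, by (A1). Let $M_\varphi$ be multiplication by $\varphi$ on this space and zero on its orthogonal complement. It is bounded by the closed graph theorem, and $\varphi\mapsto M_\varphi$ is an algebra homomorphism modulo operators of finite rank. In particular, $M_\varphi$ is Fredholm if $\varphi$ has no zero on $\Gamma$.

For such $\varphi$, the form \eqref{eq:form} is Hilbert--Schmidt exactly when $M_\varphi$ is unitary modulo Hilbert--Schmidt operators. We then call $\varphi$ \textit{almost unitary}. This shows that $\cU_H$ is a group. If $D=\C$, then $M_\varphi-\lambda$ is Fredholm for $\lambda\ne\varphi(\infty)$, so the essential spectrum of $M_\varphi$ is $\{\varphi(\infty)\}$. In the plane, every almost unitary $\varphi$ therefore lies in $\cU_H$.

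Let $\widehat D$ be the Riemann sphere if $D=\C$, and the Schottky double of $D$ otherwise. Denote its genus by $\mathsf g$. Elements of $\cU$ extend meromorphically to $\widehat D$. Fix $x_0\in D$, and let $W_N\subset\cM$ be the space of meromorphic functions on $\widehat D$ with no pole other than one of order at most $N$ at $x_0$.

The span $\widetilde H$ of $W_NH$ contains $H$ with finite codimension, and we extend the Hilbert norm to it. For $s\in W_N$, let $\widetilde M_s:H\to\widetilde H$ be multiplication by $s$. Then $C_s=\widetilde M_s\widetilde M_s^*$ is the covariance operator of $sX$. The real span $V$ of these operators is \textit{finite dimensional}. Let $V_0$ be the subspace of its Hilbert--Schmidt elements.

\begin{lem}\label{lem:RR}
Let $\varphi$ be meromorphic on $\widehat D$, with no zero or pole on $\Gamma$. Let $P$ be an effective divisor off $\Gamma$ that dominates its poles, and let $N\ge\deg P+2\mathsf g$. Then $L(Nx_0-P)\subset W_N$ has dimension $N-\deg P-\mathsf g+1$ and contains a function $s$ with no zero on $\Gamma$. For any such $s$ we have $\varphi s\in W_N$, and $\varphi$ is almost unitary if and only if $C_{\varphi s}-C_s\in V_0$.
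\end{lem}
\begin{proof}
By the Riemann--Roch theorem the linear system has the stated dimension and no base point. Since $\Gamma$ has real dimension at most one, almost every member has no zero on $\Gamma$. Modulo finite rank,
$C_{\varphi s}-C_s=\widetilde M_s(M_\varphi M_\varphi^*-1)\widetilde M_s^*$, and both $\widetilde M_s$ and $M_\varphi$ are Fredholm.
\end{proof}

\subsection{Formulas on the annulus}

Let $\theta(z)=\prod_{k\ge0}(1-zq^{2k})(1-q^{2k+2}/z)$ and $b_a(z)=z\theta(a/z)/\theta(\overline az)$. We use the following facts from \cite[Sections 1.2, 2.6 and 3.2]{KS}; the identity \eqref{eq:MS} goes back to \cite{MS}.

The function $b_a$ has a single zero in $\A_q$, at $a$, and $b_a'(a)>0$. Its modulus is $1$ on the outer circle and $|a|$ on the inner one. Hence
\begin{equation}\label{eq:beta}
\beta_a(z)=|b_a(z)|\,|z|^{-\log|a|/\log q}.
\end{equation}
For $X=X^r_{\A_q}$ and $b_\eta=\prod_{a\in\eta}b_a$,
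\begin{gather}
X^{\{a\}}\overset{\rm d}=b_a\,X_{\A_q}^{r|a|^2},\label{eq:MS}\\
\det K(\eta)=\frac{\theta(-r\prod_{a\in\eta}|a|^2)}{\theta(-r)}\prod_{a\in\eta}|b_\eta'(a)|.\label{eq:Frob}
\end{gather}

\subsection{Circle averages in the disk}

Let $X=X_\D^{(L)}$ with $L>1$. The norm of $H$ is that of $L^2(\nu)$, where $d\nu=(L-1)(1-|z|^2)^{L-2}dm/\pi$. For $a\in\D$, the function
\[
X_a(z)=\frac{(1-|a|^2)^{L/2}}{(1+\overline az)^L}\,X\Big(\frac{z+a}{1+\overline az}\Big)
\]
has the law of $X$. The next lemma is an instance of the Herz majorization principle; compare \cite{CHH}.

\begin{lem}\label{lem:herz}
For each $\varepsilon>0$ there are $p\in(1,2)$ and $C$ with the following property. Let $\Xi\in L^p(\mu)$ have mean zero and satisfy $\Xi(X(e^{i\alpha}\cdot))=e^{il\alpha}\Xi(X)$ for some $l\in\Z$. Then, for $j\in\Z$ and $0<\rho<1$,
\[
\Big\|\int_0^{2\pi}e^{ij\alpha}\,\Xi(X_{\rho e^{i\alpha}})\,d\alpha\Big\|_p\le C(1-\rho)^{1/2-\varepsilon}\|\Xi\|_p .
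\]
\end{lem}
\begin{proof}
Let $P_l$ be the spectral projections of the rotations $X\mapsto X(e^{i\alpha}\cdot)$, and let $(U\Xi)(X)=\Xi(X_\rho)$. The integral is $2\pi P_kUP_l(1-\bE)\Xi$ for some $k$. The operator $P_kUP_l(1-\bE)$ has norm at most $2$ on $L^1(\mu)$. By the Riesz--Thorin theorem it suffices to show that its norm on $L^2(\mu)$ is at most
\[
\phi(\rho)=\frac1{2\pi}\int_0^{2\pi}\frac{\sqrt{1-\rho^2}}{|e^{i\alpha}-\rho|}\,d\alpha=O\Big(\sqrt{1-\rho}\,\log\frac2{1-\rho}\Big).
\]

The Wiener chaos decomposition embeds the mean zero part of $L^2(\mu)$ isometrically and equivariantly in $(H\oplus\overline H)\otimes\mathcal K$, where $\mathcal K$ is the full Fock space of $H\oplus\overline H$. So $\Xi$ becomes a $(\mathcal K\oplus\mathcal K)$-valued function on $\D$. Let $N_\Xi(z)$ be its norm at $z$, multiplied by $(1-|z|^2)^{L/2}$. With respect to the invariant measure $K(z,z)\,d\nu$ we have
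\[
\|N_\Xi\|_2=\|\Xi\|_2,\qquad|\bra\Xi,\Xi'\ket|\le\bra N_\Xi,N_{\Xi'}\ket.
\]
M\"obius maps act on $N_\Xi$ by composition, so $N_\Xi$ is radial when $\Xi$ is an eigenfunction of the rotations. For two such functions,
$|\bra U\Xi,\Xi'\ket|\le\bra\mathcal AN_\Xi,N_{\Xi'}\ket$,
where $\mathcal A$ averages over hyperbolic circles of radius $d(0,\rho)$. The square root of the Poisson kernel is a positive eigenfunction of $\mathcal A$ with eigenvalue $\phi(\rho)$. Schur's test gives $\|\mathcal A\|\le\phi(\rho)$.
\end{proof}

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:gibbs}}

\begin{prop}\label{prop:abel}
Let $X$ and $\widetilde X$ both have law $\mu$, and suppose that they have the same zeros outside $B$. Then $\varphi=\widetilde X/X\in\cU_H$ a.s.
\end{prop}
\begin{proof}
\textit{Step 1: boundary behavior.} Let $\xi$ and $\widetilde\xi$ be the zeros in $B$. The function $v=\log(|\varphi|\beta_\xi/\beta_{\widetilde\xi})$ is harmonic in $D$. Note that the law of $|X(z)|/\sqrt{K(z,z)}$ does not depend on $z$.

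Suppose that $D=\C$. Then $\sup_z\bE\big|\log|\varphi(z)|\big|<\infty$. By Fatou's lemma, the circle means of $\big|\log|\varphi|\big|$ are a.s.\ bounded along a sequence of radii $R\to\infty$. Those of $|v|$ are then $O(\log R)$, so $v$ is constant. The same bound now forces $\#\xi=\#\widetilde\xi$. Thus $\varphi$ is rational and $\varphi(\infty)\ne0,\infty$.

Suppose that $D$ is bounded. Move the boundary circles into $D$ by a distance $t$, and let $\omega_t$ be the harmonic measure of the smaller domain seen from a fixed point $z_0$. The variables
\[
Z_t=\int\log\big(|X(z)|/\sqrt{K(z,z)}\big)\,d\omega_t(z)
\]
have constant mean and bounded variance. By \eqref{eq:logcov}, (A2) and dominated convergence, $\mathrm{Cov}(Z_{t'},Z_t)\to0$ as $t\to0$ with $t'$ fixed. Choose $t_k\to0$ with $\mathrm{Cov}(Z_{t_j},Z_{t_k})\le2^{-k}$ for $j<k$. The Ces\`aro means of $Z_{t_k}$ converge in $L^2$ to a constant, and those of $\widetilde Z_{t_k}$ converge to the same constant. Since $v(z_0)=\widetilde Z_t-Z_t+o(1)$ a.s., we get $v(z_0)=0$ a.s. Hence $v\equiv0$, and $\varphi\in\cU$ by reflection.

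\textit{Step 2: $\varphi$ is almost unitary.} Fix $N$ and write $V=V_0\oplus V_1$ in the notation of Section \ref{sec:mult}. Consider Hermitian operators $T$ on $\widetilde H$ whose range lies in the span of finitely many reproducing kernels at points of $D\setminus\{x_0\}$. The form $q_T(u)=\bra Tu,u\ket$ involves finitely many values of $u$, so $q_T(sX)$ is defined for $s\in W_N$. Its mean is $\tr(TC_s)$ and its variance is at most $\|C_s\|^2\|T\|_2^2$.

For $\varepsilon>0$, the functionals $C\mapsto\tr(TC)$ on $V_1$ with $\|T\|_2\le\varepsilon$ form a symmetric convex set. They are unbounded at each nonzero $C\in V_1$, because $C$ is not Hilbert--Schmidt. As $\dim V_1<\infty$, they exhaust the dual of $V_1$.

Consequently, for each functional $\lambda$ on $V$ that vanishes on $V_0$, there are $T_k$ with $\|T_k\|_2\le2^{-k}$ and $\tr(T_kC)\to\lambda(C)$ for all $C\in V$. Then a.s.
\[
q_{T_k}(sX)\to\lambda(C_s)\qquad\text{for all }s\in W_N.
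\]
The null set does not depend on $s$, since both sides are Hermitian forms on a finite-dimensional space. The same holds for $\widetilde X$. We impose these statements for all $N$, and for a basis of such $\lambda$.

Now choose $N$ and $s$ for the random function $\varphi$ by Lemma \ref{lem:RR}. From $s\widetilde X=(\varphi s)X$ we get $\lambda(C_s)=\lambda(C_{\varphi s})$ for all $\lambda$. So $C_{\varphi s}-C_s\in V_0$, and $\varphi$ is almost unitary. By Step 1 and Section \ref{sec:mult}, $\varphi\in\cU_H$.
\end{proof}

\noindent\textit{Proof of (i).} We first show that the equivalence relation is closed in the disjoint union of the spaces of $n$-point sets. Let $\varphi_k\in\cU_H$ have divisors $\eta_k-\xi_k$, with $\xi_k\to\xi$ and $\eta_k\to\eta$. Since $|\varphi_k|=\beta_{\eta_k}/\beta_{\xi_k}$, a subsequence converges near $\Gamma$ to some $\varphi\in\cU$ with divisor $\eta-\xi$.

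Let $P_k$ consist of $\xi_k$ and, if $D$ is bounded, the mirror image of $\eta_k$ in $\widehat D$. Define $P$ in the same way. For large $N$, the spaces $L(Nx_0-P_k)$ have the same dimension as $L(Nx_0-P)$, so they converge to it by Hurwitz's theorem. In Lemma \ref{lem:RR} we may therefore take $s_k\to s$, and then $\varphi_ks_k\to\varphi s$ in $W_N$. Since $V_0$ is closed in $V$, we get $\varphi\in\cU_H$.

For a closed relation, saturations of compact sets are closed. The saturations of the closures of a countable base of relatively compact sets separate the classes. Their indicators give the Borel map $[\,\cdot\,]$.

Take two conditionally independent copies of $X$ given $\cZ\setminus B$. By Proposition \ref{prop:abel} they have the same $[\xi]$ and the same $Y$. Hence these are a.s.\ functions of $\cZ\setminus B$. \qed

\medskip
\noindent\textit{Proof of (ii).} The set $\cZ\setminus B$ is the zero set of $Y$. By (i), conditioning on it is the same as conditioning on $([\xi],Y)$. Let $\mathsf P_\eta$ be the law of $|X^\eta|/\beta_\eta$, and put
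\[
w(\eta,y)=\frac{\prod_{a\in\eta}\beta_\eta'(a)^2\,y(a)^2}{\det K(\eta)}.
\]
A subset $\eta$ of $\cZ\cap B$ equals $\cZ\cap B$ exactly when $|X|/\beta_\eta>0$ on $B$. So by \eqref{eq:KR}, the joint law of $(\xi,Y)$ is a constant multiple of
\[
\mathbf 1\{y>0\text{ on }B\}\;w(\eta,y)\,\mathsf P_\eta(dy)\,\Lambda(d\eta).
\]
The density in \eqref{eq:RN} is invariant under a change of phase, so it is a function of the modulus. Hence the measures $\mathsf P_\eta$ in a class $c$ are equivalent to each other and to $\mathsf P^c=\int\mathsf P_\eta\,\Lambda^c(d\eta)$. By Bayes' formula, the law of $\xi$ given $[\xi]=c$ and $Y$ is proportional to
\[
w(\eta,Y)\,\frac{d\mathsf P_\eta}{d\mathsf P^c}(Y)\,\Lambda^c(d\eta).
\]
Dividing by $(d\mathsf P_\xi/d\mathsf P^c)(Y)$ and using \eqref{eq:RN}, we obtain \eqref{eq:gibbs}. \qed

\subsection{Proof of Corollary \ref{cor:examples}}

In both cases $K(z,z)\to\infty$ at the boundary and bounded functions are dense in $H$. This gives (A2).

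(i) Multiplication by $z$ and the backward shift $Su=(u-u(0))/z$ are weighted shifts whose weights tend to $1$. So both have spectral radius $1$. It follows that functions analytic near $\overline\D$ are multipliers, and that $(u-u(a))/(z-a)=S(1-aS)^{-1}u\in H$. This gives (A1).

For $\varphi(z)=z$, the form \eqref{eq:form} has eigenvalues $(1-L)/(n+L)$, which are square summable. By M\"obius invariance every Blaschke factor lies in $\cU_H$.

(ii) The norm is a boundary integral. So (A1) holds, and $\ell_\varphi=1$ for all $\varphi\in\cU$. Put $t(\eta)=\sum_{a\in\eta}\log|a|$. By \eqref{eq:beta}, $\beta_\eta/\beta_\xi$ is the modulus of a single-valued meromorphic function exactly when $t(\eta)-t(\xi)\in\Z\log q$. This identifies the classes. By \eqref{eq:beta} and \eqref{eq:Frob},
\[
\det K(\eta)=\frac{\theta(-re^{2t})\,e^{t^2/\log q}}{\theta(-r)}\prod_{a\in\eta}\beta_\eta'(a),\qquad t=t(\eta).
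\]
Since $\theta(q^2z)=-\theta(z)/z$, adding $\log q$ to $t$ multiplies the fraction by $q/r$. Within a class, the fraction is therefore proportional to $(q/r)^{t/\log q}$, and \eqref{eq:gibbs} becomes \eqref{eq:coulomb}.

For $n\ge1$ independent uniform points in $B$, the law of $t$ modulo $\log q$ has a density, which is positive everywhere if $n$ is large. Thus $\Lambda^{[\emptyset]}$ is concentrated on $\emptyset$, and almost every other $\Lambda^c$ charges all large cardinalities. \qed

\subsection{Proof of Theorem \ref{thm:plane} (i)}

\textit{Admissibility.} Here $K(z,z)\,d\gamma=dm/\pi$, so (a) holds in expectation. The variable $I(R)$ has mean zero. By \eqref{eq:Toeplitz} it has an $L^2$ limit $I(\infty)$, and $\|I(\infty)-I(k)\|_2=O(1/k)$. The oscillation of $I$ on $[k,k+1]$ is at most $k^{-2}\int_{k<|z|<k+1}|X|^2d\gamma$, whose $L^2$ norm is also $O(1/k)$. Both bounds are square summable, which gives (b). Condition (c) follows from ergodicity \cite[Proposition 2.3.7]{HKPV}. Conditions (a) and (b) also hold for $X^\xi$, which differs from $X$ by a random element of $H$.

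\textit{The classes.} Let $\#\xi=\#\eta=n$, $\varphi=p_\eta/p_\xi$ and $\psi=|\varphi|^2-1$. The form \eqref{eq:form} is $\int\psi|u|^2d\gamma$. Let $A$ represent it on $H_\xi$, and let $K_\xi$ be the kernel of $H_\xi$. Fix $R_0$ with $\xi,\eta\subset\D_{R_0}$.

The contribution of $\D_{R_0}$ to $A$ is of trace class, since $\psi(z)K_\xi(z,z)$ is bounded there. Outside,
\[
\psi=2\Re(c/z)+O(|z|^{-2}),\qquad c=\sum_{a\in\xi}a-\sum_{a\in\eta}a .
\]
The error term is Hilbert--Schmidt by \eqref{eq:Toeplitz}. The main term has matrix elements asymptotic to $c/\sqrt k$ between the normalized monomials $e_{k+1}$ and $e_k$. So $\varphi\in\cU_H$ exactly when $c=0$.

Thus $[\xi]=(n,s)$, and $\Lambda^{[\xi]}$ is the normalized Lebesgue measure that appears below \eqref{eq:DLR}. As $Y=|g|$, Theorem \ref{thm:gibbs} (i) gives the second assertion.

\textit{The Boltzmann factor.} Let $c=0$, and let $\Delta$ denote the Vandermonde determinant. We claim that
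\begin{equation}\label{eq:ellplane}
\ell_\varphi(X^\xi)=\frac{\det K(\eta)\,|\Delta(\xi)|^2}{\det K(\xi)\,|\Delta(\eta)|^2}\;e^{-\cE(\varphi X^\xi,\,X^\xi)}.
\end{equation}
Since $\prod_{a\in\eta}|p_\eta'(a)|^2=|\Delta(\eta)|^4$, substituting this in \eqref{eq:gibbs} gives \eqref{eq:DLR}.

Let $\mathcal P_N$ be the space of polynomials of degree at most $N$. Let $K_N$ and $K_{N,\xi}$ be the kernels of $\mathcal P_N$ and $\mathcal P_N\cap H_\xi$, and let $A_N$ be the compression of $A$ to the latter space. Then $\|A_N-A\|_2\to0$.

The basis $1,z,\dots,z^{n-1},p_\xi,zp_\xi,\dots,z^{N-n}p_\xi$ of $\mathcal P_N$ is unitriangular in the monomials, so its Gram determinant does not depend on $\xi$. It is the product of two factors: the Gram determinant of the $z^jp_\xi$, and that of $1,\dots,z^{n-1}$ in the quotient by $\mathcal P_N\cap H_\xi$. The second factor is $|\Delta(\xi)|^2/\det K_N(\xi)$. Hence
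\[
\det(1+A_N)=\frac{\mathrm{Gram}(z^jp_\eta)}{\mathrm{Gram}(z^jp_\xi)}=\frac{\det K_N(\eta)\,|\Delta(\xi)|^2}{\det K_N(\xi)\,|\Delta(\eta)|^2}.
\]
Next we show that
\[
\tr A_N=\int\psi(z)K_{N,\xi}(z,z)\,d\gamma\;\longrightarrow\;\tau:=\lim_{R\to\infty}\int_{\D_R}\psi(z)K_\xi(z,z)\,d\gamma .
\]
On $\D_{R_0}$ this is dominated convergence. Outside, $\psi$ is bounded and the diagonal of the rank $n$ kernel $K_N-K_{N,\xi}$ converges in $L^1(\gamma)$. The remaining term $K_N(z,z)e^{-|z|^2}$ is radial and increases to $1$, while the circle means of $\psi$ are $O(|z|^{-4})$. This proves the convergence.

Therefore $\det_2(1+A)$ equals the fraction in \eqref{eq:ellplane} times $e^{-\tau}$. By \eqref{eq:Toeplitz}, $Q_A=\cE(\varphi X^\xi,X^\xi)-\tau$. Now \eqref{eq:RN} gives \eqref{eq:ellplane}. \qed

\subsection{Proof of Theorem \ref{thm:plane} (ii)}

Multiply $F$ by an independent uniform phase. The DLR equation then also holds given $(g,n,s)$. Fix a polynomial $h$.

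\textit{Step 1: good radii.} By (a) and the sub-mean value inequality,
\begin{equation}\label{eq:upper}
|F(z)|\le C(1+|z|)^{3/2}e^{|z|^2/2}
\end{equation}
with a random constant $C$. So $F$ has order two and its indicator function $h_F$ is at most $1/2$.

Levin's theorem \cite[Chapter IV, Theorem 3]{Lev} says that the lower limit of $R^{-2}\#\{\text{zeros in }\D_R\}$ is at most $\pi^{-1}\int_0^{2\pi}h_F(\alpha)\,d\alpha$, with equality only for functions of completely regular growth. The latter means that $R^{-2}\log|F(Re^{i\alpha})|\to h_F(\alpha)$ uniformly in $\alpha$, as $R\to\infty$ outside a set of density zero. By (c), equality holds and $h_F\equiv1/2$.

Put $\epsilon(R)=\min\big(1,\big|R^{-2}\min_{|z|=R}\log|F|-\frac12\big|\big)$. By dominated convergence, $T^{-1}\int_T^{2T}\bE[\epsilon(R)]\,dR\to0$. So there are deterministic radii $R_k\to\infty$ with $\sum\bE[\epsilon(R_k)]<\infty$. Almost surely, along $R=R_k$,
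\begin{equation}\label{eq:lower}
\min_{|z|=R}|F(z)|\ge e^{R^2/2-o(R^2)}.
\end{equation}
From now on $R=R_k$, $B=\D_R$ and $F=pg$ with $p=p_\xi$. All estimates are pathwise. The symbol $\varepsilon_R$ stands for any quantity bounded by $e^{-R^2/2+o(R^2)}$, so it absorbs powers of $R$.

\textit{Step 2: approximation of $h$.} For a polynomial $t$ of degree at most $n-2$, we have $tg=Ft/p\in L^2(\gamma)$ by (a). Let $t$ be the one that minimizes $\|h-tg\|$, with $t=0$ if $n<2$. It is essential that \textit{$t$ depends only on $(g,n)$}. We claim that
\begin{equation}\label{eq:approx}
\|h-tg\|\le\varepsilon_R .
\end{equation}
A competitor may depend on all of $F$. Let $\sigma_0$ be the sum of the principal parts of $h/F$ in $\D_R$. Then
\[
\frac1{2\pi i}\oint_{|w|=R}\frac{h(w)}{F(w)}\frac{dw}{w-z}=
\begin{cases}h(z)/F(z)-\sigma_0(z),&|z|<R,\\-\sigma_0(z),&|z|>R.\end{cases}
\]
By \eqref{eq:lower}, $|h/F|\le\varepsilon_R$ on the contour. Hence $c=\lim_{z\to\infty}z\sigma_0(z)$ satisfies $|c|\le\varepsilon_R$. Fix a zero $a_0$ of $F$ and put $\sigma_1=\sigma_0-c/(z-a_0)$. For large $R$, the function $p\sigma_1$ is a polynomial of degree at most $n-2$. The error $u=h-F\sigma_1$ is entire, and
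\begin{align*}
|u|&\le\varepsilon_R\big(|F|+|F/(z-a_0)|\big)&&\text{for }|z|\le R-1,\\
|u|&\le|h|+\varepsilon_R|F|/|z|^2&&\text{for }|z|\ge R+1.
\end{align*}
For the second line, apply the maximum principle to $z^2\sigma_1$. That line and \eqref{eq:upper} give $|u|\le e^{o(R^2)}$ on $|z|=R+1$, hence also for $R-1\le|z|\le R+1$. Integrating the three bounds against $\gamma$ and using (a), we get $\|u\|\le\varepsilon_R$. This proves \eqref{eq:approx}.

It follows that $|h-tg|\le\varepsilon_Re^{|z|^2/2}$ everywhere. By \eqref{eq:lower}, the function $\sigma=t/p=tg/F$ satisfies $|\sigma|\le\varepsilon_R$ on $|z|=R$. By Rouch\'e's theorem, all zeros of $p+t$ lie in $\D_R$ for large $R$. The maximum principle outside $\D_R$ gives
\begin{equation}\label{eq:sigma}
\sigma(z)=c_2z^{-2}+O(\varepsilon_R|z|^{-3}),\qquad|c_2|\le\varepsilon_R,\qquad|z|\ge R.
\end{equation}

\textit{Step 3: the cost of the move.} The map from roots to coefficients has real Jacobian $|\Delta|^2$. So, given $(g,n,s)$, the polynomial $p$ has a density $f$ on the affine space of polynomials $z^n-sz^{n-1}+\cdots$, with
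\[
f(P)\propto\mathbf 1\{\text{all zeros of }P\text{ lie in }\D_R\}\prod_{P(a)=0}|g(a)|^2\;e^{-\cE(Pg,F)} .
\]
We claim that a.s.
\begin{equation}\label{eq:ratio}
\frac{f(p+t)}{f(p)}\longrightarrow e^{-2\Re\bra h,F\ket-\|h\|^2},\qquad\bra h,F\ket=\int h\overline F\,d\gamma .
\end{equation}
First,
\[
\cE(F+tg,F)=\|tg\|^2+2\Re\int_{\D_R}tg\overline F\,d\gamma+2\Re\lim_{R'\to\infty}\int_{R<|z|<R'}\sigma|F|^2d\gamma .
\]
By \eqref{eq:approx} and (a), the first two terms tend to $\|h\|^2$ and $2\Re\bra h,F\ket$. By \eqref{eq:sigma}, (a) and (b), the third tends to zero.

Second, $g$ has no zero in $\overline{\D_R}$. The argument principle and an integration by parts give
\begin{equation}\label{eq:resultant}
\sum_{(p+t)(a)=0}\log g(a)-\sum_{p(a)=0}\log g(a)=-\frac1{2\pi i}\oint_{|z|=R}\log(1+\sigma)\,\frac{g'}g\,dz .
\end{equation}
By \eqref{eq:upper}, $|F'|\le e^{R^2/2+o(R^2)}$ on $\D_{R+1}$. With \eqref{eq:lower}, this shows that $|F'/F|\le e^{o(R^2)}$ on the contour, and that every zero of $F$ is at distance at least $e^{-o(R^2)}$ from it. Since $n=O(R^2)$, we obtain $|g'/g|\le e^{o(R^2)}$ there. So \eqref{eq:resultant} tends to zero, which proves \eqref{eq:ratio}.

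\textit{Step 4: conclusion.} Given $(g,n,s)$, the map $P\mapsto P+t$ is a translation of the affine space. So for every measurable $\Phi\ge0$,
\[
\bE\Big[\Phi(F+tg)\,\frac{f(p+t)}{f(p)}\Big]\le\bE[\Phi(F)] .
\]
Write $F=\sum x_jz^j/\sqrt{j!}$ and $x=(x_0,\dots,x_d)$. Let $h$ have degree at most $d$, with coefficient vector $y$ in the same basis. Take $\Phi(F)=\Phi_0(x)e^{|x|^2}$, where $\Phi_0\ge0$ is continuous with compact support. By \eqref{eq:approx}, \eqref{eq:ratio} and Fatou's lemma,
\[
\bE\big[\Phi_0(x+y)\,e^{|x|^2}\big]\le\bE\big[\Phi_0(x)\,e^{|x|^2}\big].
\]
This holds for all $y$ and $\Phi_0$, so it is an equality. Thus $e^{|x|^2}$ times the law of $x$ is a translation invariant Radon measure on $\C^{d+1}$. Hence $x$ is standard Gaussian for every $d$. \qed

\subsection{Proof of Theorem \ref{thm:tail}}
\subsubsection{The plane, and the disk with $L<1/2$}

Condition $X_\C$ on a tail event $E$ of positive probability. Since $E$ is determined by $|g|$ for every $R$, the conditioned function still satisfies the DLR equations. By Theorem \ref{thm:plane} (ii), its zeros have the unconditioned law. Hence $E$ has probability one.

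For $0<L<1/2$, consider the number of zeros of $X_\D^{(L)}$ in $\D_\rho$. By \cite[Theorem 1]{BN}, after centering and division by its standard deviation, it converges in $L^2$ as $\rho\to1$ to a variable of variance one. The standard deviation tends to infinity, so the limit is tail measurable.

\subsubsection{The disk with $L\ge1$}\label{sec:disk}

The case $L=1$ follows from \cite{PV,OO}, so let $L>1$. Let $J$ be the indicator of a tail event. It is unchanged when one zero is removed. We verify the hypothesis of Lemma \ref{lem:stein} by integrating by parts in the position of a zero.

Let $h$ be a monomial and $\Psi$ a cylinder function. Let $\chi$ be smooth and radial, equal to $0$ within distance $\delta$ of $\Gamma$ and to $1$ beyond distance $2\delta$, with $k$th derivatives $O(\delta^{-k})$. We shall use the formula
\begin{equation}\label{eq:residue}
\sum_a\phi(a)\operatorname{Res}_af=-\frac1\pi\int f\,\dbar\phi\,dm,
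\end{equation}
valid for $\phi\in C^1_c(D)$ and meromorphic $f$ with simple poles.

\textit{Step 1: the weight of one zero.} Here let $b_a(z)=(z-a)/(1-\overline az)$. By \eqref{eq:KR} and \eqref{eq:RN},
\begin{equation}\label{eq:GNZ}
\bE\sum_{a\in\cZ}\frac{\Phi(a,X/b_a)}{X'(a)}=\frac1\pi\,\bE\int_\D\overline{X(a)}\,w_a(X)\,\Phi(a,X)\,dm(a),
\end{equation}
where $w_a=(1-|a|^2)^{L-1}\ell_{b_a}$. By M\"obius invariance, the determinant in $\ell_{b_a}$ does not depend on $a$. A direct integration gives
\[
\int_{\D_\rho}(1-|b_a|^2)K(z,z)\,d\nu=(L-1)\log\frac{1-|a|^2\rho^2}{1-\rho^2}.
\]
Hence, for $\mu$-a.e.\ $u$,
\begin{equation}\label{eq:w}
w_a(u)=C_L\lim_{\rho\to1}(1-\rho^2)^{L-1}\exp\Big(\int_{\D_\rho}(1-|b_a|^2)|u|^2d\nu\Big).
\end{equation}
We take such limits along $\rho=1-2^{-k}$. The function $1-|b_a(z)|^2$ and its derivatives in $a$ are $O(1-|z|)$, locally uniformly in $a$. By \eqref{eq:Toeplitz} and the Sobolev embedding, the logarithms in \eqref{eq:w} converge a.s.\ in $C^1_{\rm loc}$ as functions of $a$.

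Put $\kappa(a,z)=-\partial_a\log|b_a(z)|^2$, so that
\[
\kappa(a,z)=\frac1{z-a}-\frac{\overline z}{1-a\overline z}=\frac{1-|z|^2}{(z-a)(1-a\overline z)},
\]
and let $\Theta(a)=\lim_{\rho\to1}\int_{\D_\rho}\kappa(a,z)|X(z)|^2d\nu(z)$. For $|z|>|a|$, the function $\kappa$ is analytic in $a$ and has zero circle means in $z$. By \eqref{eq:Toeplitz} the limit exists a.s., locally uniformly, and
\begin{equation}\label{eq:Theta}
\dbar\Theta=-\pi|X|^2\frac{d\nu}{dm},\qquad\bE[\Theta(a)]=-\frac{(L-1)\overline a}{1-|a|^2}.
\end{equation}
By \eqref{eq:w}, at every zero $a$ of $X$ the value of $\partial_a\log w_a(u)$ at $u=X/b_a$ is $\Theta(a)$.

\textit{Step 2: integration by parts.} Apply \eqref{eq:GNZ} to
\[
\Phi(a,u)=J(u)\,w_a(u)^{-1}\,\partial_a\big[w_a(u)\,\chi(a)h(a)\,\Psi(b_au)\big].
\]
The integrand is integrable, because $\ell_{b_a}$ is bounded in $L^{p}(\mu)$ for some $p>1$ and the other factors have all moments, locally uniformly in $a$. Since $\partial_a\overline{X(a)}=0$, the right side vanishes. We obtain $\bE[J(\Psi S_\delta+R_\delta)]=0$, where
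\begin{align*}
S_\delta&=\sum_{a\in\cZ}\frac{\partial(\chi h)(a)+\chi(a)h(a)\Theta(a)}{X'(a)},\\
R_\delta&=\sum_{a\in\cZ}\frac{\chi(a)h(a)}{X'(a)}\sum_j\Big(\frac{X(z_j)\,\partial_j\Psi_0}{a-z_j}+\frac{\overline{z_jX(z_j)}\;\dbar_j\Psi_0}{1-a\overline{z_j}}\Big).
\end{align*}
We evaluate $R_\delta$ by \eqref{eq:residue}. Taking into account the poles at $a=z_j$, we get for small $\delta$
\begin{equation}\label{eq:R}
R_\delta=-\partial_h\Psi+O\Big(\int\frac{|\nabla\chi|}{|X|}\,dm\Big).
\end{equation}
The error has expectation $O(\delta^{L/2})$. Therefore
\begin{equation}\label{eq:almoststein}
\bE[J\,\partial_h\Psi]=\lim_{\delta\to0}\bE[J\Psi S_\delta].
\end{equation}

\textit{Step 3: the limit of $S_\delta$.} By \eqref{eq:residue} and \eqref{eq:Theta},
\begin{equation}\label{eq:S}
S_\delta=\int\chi h\overline X\,d\nu-\frac1\pi\int\frac{\dbar\partial(\chi h)+h\Theta\,\dbar\chi}{X}\,dm .
\end{equation}
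The first term tends to $\bra h,X\ket$ in $L^2$. For the second, note that
$\kappa\big(a,\frac{z+a}{1+\overline az}\big)=\kappa(0,z)/(1-|a|^2)$. So $(1-|a|^2)(\Theta(a)-\bE[\Theta(a)])$ is the variable $\Theta(0)$ computed from $X_a$. Also $1/X(a)=(1-|a|^2)^{L/2}/X_a(0)$.

In polar coordinates, the second term of \eqref{eq:S} is thus a finite sum of expressions
\[
\int_{1-2\delta}^{1-\delta}O(\delta^{L/2-2})\int_0^{2\pi}e^{ij\alpha}\,\Xi(X_{\rho e^{i\alpha}})\,d\alpha\,d\rho,
\]
with $\Xi=1/X(0)$ or $\Xi=\Theta(0)/X(0)$. Both variables belong to $L^p(\mu)$ for all $p<2$, are odd in $X$, and are eigenfunctions of the rotations. By Lemma \ref{lem:herz}, each expression is $O(\delta^{(L-1)/2-\varepsilon})$ in $L^1$.

Since $L>1$, we conclude that $S_\delta\to\bra h,X\ket$ in $L^1$. By \eqref{eq:almoststein} and Lemma \ref{lem:stein}, $J$ is constant.

\subsubsection{The annulus}

Moving a single zero changes the class, so we first let $r$ vary. Let $\mu_r$ be the law of $X_{\A_q}^r$, and let $\widehat\bE$ denote integration with respect to $\mu_r(dX)\,dr/(r\theta(-r))$. By \eqref{eq:Frob}, $b_a'(a)/K(a,a)=\theta(-r)/\theta(-r|a|^2)$. Hence \eqref{eq:KR} and \eqref{eq:MS} give
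\[
\widehat\bE\sum_{a\in\cZ}\frac{\Phi(a,r|a|^2,X/b_a)}{X'(a)}=\frac1\pi\,\widehat\bE\int_{\A_q}\overline{X(a)}\,\Phi(a,r,X)\,dm(a).
\]
Let $J$, $\Psi$ and $\chi$ be as in Section \ref{sec:disk}. Let $h=z^n$ with $n\in\Z$, and let $\psi\in C_c^\infty(0,\infty)$. We take
\[
\Phi(a,r,u)=J(u)\,\partial_a\big[\chi(a)h(a)\,\psi(r/|a|^2)\,\Psi(b_au)\big],
\]
for which the right side again vanishes.

As functions of $a\in\overline{\A_q}$, both $\partial_a\log|a|^2=1/a$ and $\partial_a\log\overline{b_a(z)}=-\partial_a\log\theta(a\overline z)$ are analytic. The function $\partial_a\log b_a(z)=\partial_a\log\theta(a/z)$ is meromorphic, and its only pole is $a=z$, with residue $1$. So the computation \eqref{eq:R} applies, and the term containing $\psi'$ joins the error. We obtain
\begin{equation}\label{eq:annstein}
\widehat\bE[J\psi\,\partial_h\Psi]=\lim_{\delta\to0}\widehat\bE[J\psi\Psi S_\delta],\qquad S_\delta=-\frac1\pi\int\frac{\dbar\partial(\chi h)}X\,dm .
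\end{equation}

We claim that $S_\delta$ is bounded in $L^2(\mu_r)$, locally uniformly in $r$. The function $\dbar\partial(\chi h)$ is $O(\delta^{-2})$ and has angular frequency $n$. It is supported in two collars of area $O(\delta)$, on which $K(z,z)\asymp1/\delta$. Split $1/X$ into $\overline X/K(z,z)$ and a remainder. The first part contributes $O(1)\overline{\zeta_n}$.

For the remainder, let $\varrho(z,w)$ be the correlation coefficient of $X(z)$ and $X(w)$. Since $K(z,z)$ decreases in $r$, \eqref{eq:MS} gives $1-|\varrho(z,w)|^2\ge|b_w(z)|^2$. On the outer collar $\mathcal C$, \eqref{eq:beta} then yields
\[
\log\frac1{1-|\varrho(z,w)|^2}\le2G(z,w)+O(\delta^2).
\]
The means of $G(\cdot,w)$ over concentric circles in $\mathcal C$ are $O(\delta)$. So the integral of the right side over $\mathcal C\times\mathcal C$ is $O(\delta^3)$. By \eqref{eq:invcov}, the second moment contributed by $\mathcal C$ is $O(\delta^{-4}\cdot\delta\cdot\delta^3)=O(1)$. The inner collar is treated in the same way, because $|\varrho|$ is invariant under $(z,w,r)\mapsto(q/z,q/w,q^2/r)$ \cite[Proposition 1.1]{KS}. This proves the claim.

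With $J=1$, \eqref{eq:annstein} says that $S_\delta\to\bra h,X\ket$ when tested against the functions $\psi\Psi$. These are total in $L^2$. By the claim, $S_\delta\to\bra h,X\ket$ weakly in $L^2$ over compact ranges of $r$. Inserting this in \eqref{eq:annstein} for general $J$, we get
\[
\widehat\bE\big[\psi J\,(\partial_h\Psi-\Psi\bra h,X\ket)\big]=0 .
\]
A countable family of $\Psi$ suffices in Lemma \ref{lem:stein}. Hence $J$ is $\mu_r$-a.s.\ constant for almost every $r$.

Finally, fix any $r$. For almost every $a$, the function $J$ takes $\mu_{r|a|^2}$-a.s.\ a constant value $j(a)$. By \eqref{eq:KR} and \eqref{eq:MS}, we have $\mu_r$-a.s.\ $J=j(a)$ for all $a\in\cZ$. The two-point correlation function is positive off the diagonal \cite[Section 1.3]{KS}, so $j$ is constant almost everywhere.

It remains to see that $\cZ\ne\emptyset$ a.s. If $X$ has no zero, the circle means of $\log|X|$ are bounded. But they differ from $\frac12\log K(z,z)$, which tends to infinity at the boundary, by variables that are bounded in $L^2$. Hence $\cZ\neq\emptyset$ a.s., and $J$ is $\mu_r$-a.s.\ constant. \qed

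\section{Concluding Remarks}\label{sec:remarks}

The proofs use no determinantal structure, apart from the known case $L=1$. Multiplication by $\cU_H$ moves finitely many zeros and yields the conditional laws. Interpolation at the zeros then approximates a Cameron--Martin shift by such moves, and this yields uniqueness and the zero-one laws. We close with some open problems.

\begin{description}
\item[(1)] Is the tail trivial for $X_\D^{(L)}$ with $1/2\le L<1$? The error in Section \ref{sec:disk} is of order $\delta^{(L-1)/2}$, so that argument stops at $L=1$.
\item[(2)] What are the pure phases for $L<1/2$? The limit found in \cite{BN} suggests that the tail is generated by the renormalized boundary values of $|X|^2$.
\item[(3)] Is there an analogue of Theorem \ref{thm:plane} (ii) on the disk and the annulus, under pathwise growth conditions only?
\item[(4)] Which GAFs satisfying (A1) and (A2) have a trivial tail? Some restriction on growth is to be expected, since for the entire functions of infinite order in \cite{KN} the outside zeros determine all the inside ones.
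\end{description}

\end{document}
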